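\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\OO}{\mathcal O}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diag}{diag}

\title{On the ideals of the group algebra of $\PSL_n(\ZZ)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for $n\geq 3$ and any field, every non-zero two-sided ideal of the group algebra of $\PSL_n(\ZZ)$ has finite codimension. The same holds for its subgroups of finite index, and for $\PSL_n(\OO)$ where $\OO$ is any subring of $\QQ$. A lattice point count moves an arbitrary relation onto matrices with infinite stabilizers under a free abelian group, where it can be cut down by products of differences. To our knowledge, this gives the first finitely generated groups, other than virtually cyclic ones, whose group algebras are known to be just infinite.
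\end{abstract}

\maketitle

\section{Introduction}

For $n\geq 3$ the group $\PSL_n(\ZZ)$ is \emph{just infinite}: each of its nontrivial normal subgroups has finite index \cite{BLS,Mennicke}. This is the model case of the normal subgroup theorem of Margulis \cite{Margulis}. An infinite dimensional algebra is likewise called just infinite if each of its non-zero two-sided ideals has finite codimension. Normal subgroups give rise to ideals, so a group with a just infinite group algebra is just infinite. The converse is false. Grigorchuk, Musat and R{\o}rdam, who investigate when algebras associated to groups are just infinite, show that it fails for the Grigorchuk group \cite{GMR}. The goal of this paper is to show that the normal subgroup theorem for $\PSL_n(\ZZ)$ does extend to all ideals of the group algebra, over every field.

The search for group algebras with few ideals goes back to Kaplansky, who asked when the augmentation ideal is the only non-zero proper ideal. This holds for algebraically closed groups and Hall's universal group \cite{BHPS}, and over $\CC$ for infinite simple groups of Lie type over locally finite fields \cite{HZ}. Residually finite groups with just infinite complex group algebras are constructed in \cite{BGS}. None of these groups is finitely generated, and the only earlier finitely generated examples we know of are virtually cyclic, such as $\ZZ$.

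For $\PSL_n(\ZZ)$, the strongest results in this direction are analytic. Bekka classified its characters \cite{Bekka}, and Boutonnet and Houdayer showed that every weakly mixing unitary representation weakly contains the regular representation \cite{BH}. In particular, such a representation is faithful on the complex group algebra. These methods rest on positivity, so they only apply to ideals which are kernels of unitary representations, and not to other ideals or other fields.

Our starting point is an idea from the work of Aakre and Szak\'acs on the simplicity of Katsura algebras. They prove that a finite cyclic isotropy group of a faithful action supports a non-zero singular element exactly if it has no free orbit \cite[Prop.~2.6, Prop.~6.11, Cor.~6.12]{AS}. Their element is a product of differences $1-g^d$, one for each possible stabilizer: every point is killed by one of the factors, yet the product is not zero. (See \cite{Hume1,Hume2} for the general link between singular ideals and permutation representations.) We apply this principle to the action of a group on itself by left and right multiplication, which preserves every ideal. A product of differences then deletes the terms with unwanted stabilizers, and keeps the terms on which its factors act freely. Similar products occur in the classical intersection theorems for group rings \cite[Ch.~9]{Passman} and in \cite{BHPS}.

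Our main result is Theorem \ref{Thm: main}. It states that for $n\geq3$ and any field $K$, the algebra $KH$ is just infinite if $H$ has finite index in $\PSL_n(\ZZ)$, or if $H=\PSL_n(\OO)$ for a subring $\OO$ of $\QQ$. Consequently every infinite dimensional simple $KH$-module is faithful (Corollary \ref{Cor: faithful}). We also find that $\PSL_n(\QQ)$ has Kaplansky's property in every positive characteristic (Corollary \ref{Cor: rational}).

The obstacle is that the relevant stabilizers are usually trivial. We let two opposite abelian unipotent groups act on $\SL_n$ from the two sides. The stabilizer of a matrix is trivial if its top left $2\times2$ block is invertible, and infinite cyclic if this block has rank one. The main new step, Theorem \ref{Thm: singular corners}, produces a relation supported on matrices of the second kind. It uses the ergodicity of the geodesic flow to shorten almost every matrix of the first kind modulo the ideal, and then compares dimensions. Products of differences reduce the resulting relation to a polynomial in one transvection, and bounded generation finishes the proof.

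Section 2 fixes notation and records the lemma on products of differences. Section 3 contains the facts we need about $2\times2$ matrices, which are applied to the dimension count in Section 4. The main theorem and its corollaries are proved in Section 5. Section 6 gives examples showing the role of the hypotheses.

\section{Preliminaries}

\subsection{Group algebras and transvections}

Throughout, $K$ is a field, $n\geq 3$, and ideals are two-sided. For a set $\Omega$, we write $K\Omega$ for the vector space with basis $\Omega$, and $\supp b$ for the set of basis elements occurring in $b\in K\Omega$. By $\PSL_n(\QQ)$ we mean the quotient of $\SL_n(\QQ)$ by its group of scalar matrices, which has order at most $2$. The image of a subgroup $G\leq \SL_n(\QQ)$ is denoted by $\overline G$, while a matrix and its image are denoted by the same letter.

\smallskip
\textbf{Standing assumption:} $G$ is a subgroup of $\SL_n(\QQ)$ containing the scalar matrices of $\SL_n(\QQ)$ and a finite index subgroup of $\SL_n(\ZZ)$. We fix a normal subgroup $\Delta$ of $\SL_n(\ZZ)$ of finite index $q$ with $\Delta\leq G$.
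\smallskip

Note that $G$ is Zariski dense in $\SL_n$. A \emph{transvection} is a matrix $1+v\phi$, where $v$ is a non-zero rational column and $\phi$ is a non-zero rational row with $\phi v=0$. Its \emph{center} is $\QQ v$ and its \emph{axis} is $\QQ\phi$. Since $(1+v\phi)^k=1+kv\phi$, every transvection has a nontrivial power in $\Delta$. We denote the elementary matrices by $E_{ij}(x)$.

Given an ideal $I$ of $K\overline G$, we call $g\in G$ \emph{algebraic modulo $I$} if $f(g)\in I$ for some non-zero polynomial $f$. Equivalently, the image of $K\langle g\rangle$ in $K\overline G/I$ is finite dimensional. For $k\neq 0$, this holds for $g$ exactly if it holds for $g^k$.

\begin{Theorem}[Carter--Keller \cite{CK}]\label{Thm: CK}
For each $n\geq3$ there is a number $k$ such that every matrix in $\SL_n(\ZZ)$ is a product of at most $k$ matrices $E_{ij}(x)$ with $x\in\ZZ$.
\end{Theorem}

The same statement follows for any subring $\OO$ of $\QQ$ in place of $\ZZ$. Indeed, integer column operations write any $g\in\SL_n(\OO)$ as $bg'$ with $g'\in\SL_n(\ZZ)$ and $b\in\SL_n(\OO)$ upper triangular. By Whitehead's lemma, $b$ is a product of boundedly many elementary matrices over $\OO$.

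\subsection{Free orbits and products of differences}

We use the idea of \cite[Prop.~2.6, Prop.~6.11]{AS} in the following form.

\begin{Lemma}\label{Lem: product}
Let an abelian group act on a set $\Omega$, let $b\in K\Omega$, and let $\Omega_0$ be an invariant subset meeting $\supp b$. Suppose that each $\omega\in\supp b\setminus\Om_0$ is fixed by a group element $s_\omega$ whose orbits on $\Omega_0$ are all infinite. Then
\[
\prod_{\omega\in\supp b\setminus\Omega_0}(1-s_\omega)\, b
\]
is non-zero and supported on $\Omega_0$.
\end{Lemma}

\begin{proof}
The factors commute, so their product kills every $\omega\in\supp b\setminus\Omega_0$. A finitely supported $s_\omega$-invariant function vanishes on infinite orbits, so each factor is injective on $K\Omega_0$.
\end{proof}

\subsection{Corners}

We write matrices in blocks of sizes $2$ and $n-2$, and put
\[
g=\begin{pmatrix}A&B\\ C&D\end{pmatrix},\qquad
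u^-(\xi)=\begin{pmatrix}1&0\\ \xi&1\end{pmatrix},\qquad
u^+(\eta)=\begin{pmatrix}1&\eta\\ 0&1\end{pmatrix}.
\]
We call $A=A(g)$ the \emph{corner} of $g$. We identify $\gamma\in\SL_2(\ZZ)$ with $\diag(\gamma,1)$, and set $\Gamma=\Delta\cap\SL_2(\ZZ)$, which has finite index in $\SL_2(\ZZ)$.

Let $M$ be the additive group of pairs $(\xi,\eta)$ with all entries in $q\ZZ$. It is free abelian of rank $N:=4(n-2)$, and acts on $\SL_n(\QQ)$ and $\PSL_n(\QQ)$ by $g\mapsto u^-(\xi)gu^+(\eta)$. The corresponding groups $U^-$ and $U^+$ of matrices $u^-(\xi)$ and $u^+(\eta)$ lie in $\Delta$ and are normalized by $\Gamma$. All norms are Euclidean operator norms, and $\|(\xi,\eta)\|=\max(\|\xi\|,\|\eta\|)$. Recall that $\|\gamma^{-1}\|=\|\gamma\|$ for $\gamma\in\SL_2(\RR)$.

If $A$ is invertible, then
\[
g=u^-(X)\diag(A,S)\,u^+(Y),\qquad X=CA^{-1},\quad Y=A^{-1}B,\quad S=D-CA^{-1}B.
\]
We write $X(g)$, $Y(g)$ and $S(g)$ for these matrices. For $g'=u^-(\xi)\gamma g\gamma' u^+(\eta)$ with $\gamma,\gamma'\in\Gamma$, we have
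\begin{equation}\label{Eq: coordinates}
\begin{aligned}
A(g')&=\gamma A(g)\gamma', & S(g')&=S(g),\\
X(g')&=\xi+X(g)\gamma^{-1}, & Y(g')&=\eta+\gamma'^{-1}Y(g).
\end{aligned}
\end{equation}
The formula for $A(g')$ holds for all $g$.

\begin{Lemma}\label{Lem: invertible corner}
Suppose $g\in\SL_n(\QQ)$ has an invertible corner. Then there is a finite index subgroup $\Gamma_g\leq\Gamma$ such that, for $\gamma\in\Gamma$, the set $U^-\gamma g\Gamma U^+$ depends only on the coset $\gamma\Gamma_g$.
\end{Lemma}

\begin{proof}
Let $\Gamma_g$ consist of those $\sigma\in\Gamma$ for which $\sigma':=A^{-1}\sigma A$ lies in $\Gamma$ and $(\xi,\eta):=(X\sigma^{-1}-X,\ Y-\sigma'^{-1}Y)$ lies in $M$. As $\GL_2(\QQ)$ commensurates $\SL_2(\ZZ)$ and the second requirement is a congruence condition, this is a subgroup of finite index. By (\ref{Eq: coordinates}), we have $\sigma g=u^-(\xi)g\sigma'u^+(\eta)$. The claim follows because $\Gamma$ normalizes $U^-$ and $U^+$.
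\end{proof}

\begin{Lemma}\label{Lem: singular corner}
Suppose $g\in\SL_n(\QQ)$ has a corner of rank one. Then $g$ and its image in $\PSL_n(\QQ)$ have the same stabilizer in $M$, and it is infinite cyclic. If $(\xi,\eta)$ generates it, then $\xi$ and $\eta$ have rank one and $A(g)\eta=0$. Moreover, for $\gamma,\gamma'\in\Gamma$ the stabilizer of $\gamma g\gamma'$ is generated by $(\xi\gamma^{-1},\gamma'^{-1}\eta)$.
\end{Lemma}

\begin{proof}
The action of $M$ preserves corners, so it cannot send $g$ to $-g$. A pair $(\xi,\eta)$ fixes $g$ exactly if
\[
\xi A=0,\qquad A\eta=0,\qquad \xi B=-C\eta.
\]
Choose a non-zero rational row $\mu$ and column $\nu$ with $\mu A=0$ and $A\nu=0$. Since $g$ is invertible, $\mu B\neq0$ and $C\nu\neq 0$. The rational solutions are therefore the multiples of $(C\nu\mu,\,-\nu\mu B)$. The last statement follows from
\[
u^-(\xi\gamma^{-1})\,\gamma g\gamma'\,u^+(\gamma'^{-1}\eta)=\gamma\, u^-(\xi)gu^+(\eta)\,\gamma'.\qedhere
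\]
\end{proof}

\section{Shortening corners}
\label{Sec: shortening}

In this section we fix invertible, pairwise non-proportional rational $2\times2$ matrices $A_1,\dots,A_r$, where $r\geq1$. We show that in suitable weighted norms, almost every product $\gamma A_j\gamma'$ can be refactored so that replacing $A_j$ by any other $A_i$ shortens it.

Let $L$ be a common denominator of the entries of the $A_j$. Let $\mathcal A_j$ be the set of matrices with entries in $L^{-1}\ZZ$ and determinant $\det A_j$, so that $\Gamma A_j\Gamma\subseteq\mathcal A_j$. For $A\in\mathcal A_j$, let $\theta(A)\in S^1$ be the unit vector in the direction of the longer column of $A$, taking the first column in case of a tie. The \emph{density} of a subset $\mathcal E\subseteq\mathcal A_j$ is
\[
\limsup_{R\to\infty}R^{-2}\,\bigl|\{A\in\mathcal E\colon\|A\|\leq R\}\bigr|.
\]

\begin{Lemma}\label{Lem: counting}
The following hold for each $j$.
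\begin{enumerate}
\item There is a constant $C_0$ such that for any finite union $\Theta\subseteq S^1$ of arcs of total length $\ell$, the set $\{A\in\mathcal A_j\colon\theta(A)\in\Theta\}$ has density at most $C_0\ell$. In particular, $\mathcal A_j$ has finite density.
\item For any real $2\times 2$ matrix $Z$, the difference $\|ZA\|/\|A\|-\|Z\theta(A)\|$ tends to $0$ as $\|A\|\to\infty$ in $\mathcal A_j$.
\end{enumerate}
\end{Lemma}

\begin{proof}
For (1), the matrix $LA$ is integral of fixed determinant $d\neq0$. If $x$ is its longer column, then the greatest common divisor $k$ of the entries of $x$ divides $d$. Given $x$ and its position, the other column is determined up to an integer multiple of $x/k$, and it is no longer than $x$. So there are at most $2|d|+1$ choices for it. It remains to count the lattice points $x$ in a finite union of sectors of radius $LR$, and their number is asymptotic to the area.

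For (2), let $x$ be the longer column of $A$, so $\|x\|\geq\|A\|/\sqrt2$. The other column differs from a multiple of $x$ by a vector of length $|\det A_j|/\|x\|$. Thus $A=\theta(A)y+o(1)$ for some row $y$. The claim follows from $\|Z\theta(A)y\|=\|Z\theta(A)\|\,\|y\|$.
\end{proof}

Next we choose weights which make each $A_j$ dominant in some direction. The argument is the usual one for power diagrams with cells of prescribed measure, see \cite{AHA}.

\begin{Lemma}\label{Lem: weights}
There are $c_1,\dots,c_r>0$ and $0<\rho<1$ with the following property. For each $j$ there are a real row $\alpha_j$ and column $\beta_j$ such that $\alpha_jA_j\beta_j\neq0$ and
\[
c_i|\alpha_jA_i\beta_j|<\rho\, c_j|\alpha_jA_j\beta_j|\qquad\text{for all }i\neq j.
\]
\end{Lemma}

\begin{proof}
Equip the set $S^1\times S^1$ of pairs $(\alpha,\beta)$ of unit vectors with the uniform probability measure. The functions $\varphi_j=\log|\alpha A_j\beta|$ are integrable. For $i\neq j$, the difference $\varphi_i-\varphi_j$ takes each value only on a null set, as $A_i$ and $A_j$ are not proportional. For $t\in\RR^r$, put
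\[
\Phi(t)=\int\max_j\,(t_j+\varphi_j).
\]
By dominated convergence, $\Phi$ is continuously differentiable, and $\partial\Phi/\partial t_j$ is the measure of the set where $t_j+\varphi_j$ is the strict maximum. Since $\Phi(t)\geq\max_jt_j+\min_j\int\varphi_j$, the function $\Phi$ attains a minimum on the hyperplane $\sum_jt_j=0$. At this point the partial derivatives are equal, so each of the $r$ sets has measure $1/r$. Put $c_j=\exp t_j$, pick $(\alpha_j,\beta_j)$ in the $j$th set with $\alpha_jA_j\beta_j\neq0$, and take $\rho$ close enough to $1$.
\end{proof}

We fix such $c_j$ and $\rho$ from now on. The next lemma is a form of Myrberg's theorem \cite{Myrberg}. We derive it from Moore's theorem \cite{Moore} that the flow $a_t=\diag(e^t,e^{-t})$ acts ergodically on $\Gamma'\backslash\SL_2(\RR)$ for every lattice $\Gamma'$.

\begin{Lemma}\label{Lem: Myrberg}
Let $\gamma_0\Gamma'$ be a coset of a finite index subgroup of $\SL_2(\ZZ)$. Let $\alpha$ be a real row and $p$ a real column with $\alpha p\neq0$. Then for almost every $\theta\in S^1$ there is a sequence $\gamma_k\in\gamma_0\Gamma'$ such that
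\[
\gamma_k^{-1}\theta\to0\qquad\text{and}\qquad \gamma_kZ\gamma_k^{-1}\theta\to\frac{\alpha Zp}{\alpha p}\,\theta
\]
for every real $2\times2$ matrix $Z$.
\end{Lemma}

\begin{proof}
Let $h_0\in\SL_2(\RR)$ have first column $p$ and second column in the kernel of $\alpha$. Then the top left entry of $h_0^{-1}Zh_0$ is $\alpha Zp/\alpha p$. By ergodicity, for almost every $h\in\SL_2(\RR)$ the orbit $\Gamma'\gamma_0^{-1}ha_t$ accumulates at $\Gamma'h_0$ as $t\to\infty$. By Fubini's theorem, almost every $\theta$ is proportional to the first column $he_1$ of such an $h$. Choose $t_k\to\infty$ and $\gamma_k\in\gamma_0\Gamma'$ with $h_k:=\gamma_k^{-1}ha_{t_k}\to h_0$. Then $\gamma_k^{-1}he_1=e^{-t_k}h_ke_1\to0$, and
\[
\gamma_kZ\gamma_k^{-1}he_1=h\,a_{t_k}(h_k^{-1}Zh_k)a_{-t_k}e_1\ \longrightarrow\ \frac{\alpha Zp}{\alpha p}\,he_1.\qedhere
\]
\end{proof}

\begin{Proposition}\label{Prop: shortening}
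Let $1\leq j\leq r$, let $\Gamma'$ have finite index in $\SL_2(\ZZ)$, and let $\kappa>0$. Then there are a finite set $F\subseteq\SL_2(\ZZ)$ and a set $\mathcal E\subseteq\mathcal A_j$ of density at most $\kappa$ with the following property. For every $A\in\mathcal A_j\setminus\mathcal E$, each left coset of $\Gamma'$ contains some $\gamma\in F$ such that
\begin{equation}\label{Eq: shortening}
\begin{aligned}
\|\gamma^{-1}A\|&\leq\kappa\|A\|,\\
c_i\|\gamma A_iA_j^{-1}\gamma^{-1}A\|&\leq\rho\, c_j\|A\|\quad\text{for all }i\neq j.
\end{aligned}
\end{equation}
\end{Proposition}

\begin{proof}
For $\gamma\in\SL_2(\ZZ)$, consider the open set
\[
O_\gamma=\bigl\{\theta\in S^1\colon\|\gamma^{-1}\theta\|<\kappa\text{ and } c_i\|\gamma A_iA_j^{-1}\gamma^{-1}\theta\|<\rho c_j\text{ for all }i\neq j\bigr\}.
\]
Apply Lemma \ref{Lem: Myrberg} with $\alpha=\alpha_j$, $p=A_j\beta_j$ and $Z=A_iA_j^{-1}$. By Lemma \ref{Lem: weights}, as $\gamma$ ranges over any one coset of $\Gamma'$, the sets $O_\gamma$ cover an open set of full measure. The intersection of these finitely many open sets contains a finite union $\Theta$ of closed arcs whose complement has length at most $\kappa/C_0$.

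By compactness, there is a finite set $F$ such that for each coset, the sets $O_\gamma$ with $\gamma$ in both $F$ and that coset cover $\Theta$. Again by compactness, the defining inequalities can then be met on $\Theta$ with a uniform margin. By Lemma \ref{Lem: counting} (2), the conclusion holds for all but finitely many $A$ with $\theta(A)\in\Theta$. By Lemma \ref{Lem: counting} (1), the remaining matrices have density at most $\kappa$.
\end{proof}

\section{Relations supported on singular corners}
\label{Sec: counting}

Throughout the section, $J$ is a subspace of $K\PSL_n(\QQ)$ closed under left and right multiplication by $\Delta$. We assume that $J$ contains an element
\begin{equation}\label{Eq: relation}
a=k_0g_0+k_1g_1+\dots+k_rg_r\qquad(r\geq1,\ k_j\in K\setminus\{0\},\ g_j\in\SL_n(\QQ)),
\end{equation}
where $A(g_0)$ has rank one, and the corners $A_j=A(g_j)$ for $1\leq j\leq r$ are invertible and pairwise non-proportional. We keep the notation of Section \ref{Sec: shortening} for $A_1,\dots,A_r$.

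\subsection{Matrices with invertible corners}

For $1\leq j\leq r$ and $R,T\geq1$, put
\[
\Omega_j(R,T)=\bigl\{g\in U^-\Gamma g_j\Gamma U^+\colon c_j\|A(g)\|\leq R,\ \|X(g)\|\leq T,\ \|Y(g)\|\leq T\bigr\}.
\]
Let $d(R,T)$ be the dimension of the span of $\bigcup_j\Omega_j(R,T)$ modulo $J$.

By (\ref{Eq: coordinates}), an element $g\in\Omega_j(R,T)$ is determined by $A(g)$, $X(g)$ and $Y(g)$, and the entries of these matrices have bounded denominators. So each corner is shared by $O(T^N)$ elements, and Lemma \ref{Lem: counting} gives
\begin{equation}\label{Eq: trivial bound}
d(R,T)=O(R^2T^N)\qquad\text{uniformly in }R,T\geq1.
\end{equation}
We show that the relation (\ref{Eq: relation}) improves this bound.

\begin{Proposition}\label{Prop: recursion}
Let $\tau,\varepsilon>0$. For all sufficiently large $R$, we have
\[
d(R,\tau R)\leq d\bigl(\rho R,(1+\varepsilon)\tau R\bigr)+\varepsilon R^2(\tau R)^N.
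\]
\end{Proposition}

\begin{proof}
Let $\kappa>0$ be small, and let $R$ be large in terms of $\kappa$. The implied constants below may depend on $a$, $\Delta$ and $\tau$, but not on $\kappa$ or $R$. It suffices to prove the following for each $j$: modulo $J$, the set $\Omega_j(R,\tau R)$ lies in the span of $\bigcup_i\Omega_i(\rho R,(1+\varepsilon)\tau R)$ and of $O(\kappa R^{2+N})$ further matrices.

Take $F$ and $\mathcal E$ from Proposition \ref{Prop: shortening}, with $\Gamma'=\Gamma_{g_j}$ as in Lemma \ref{Lem: invertible corner}. There are $O(\kappa R^{2+N})$ elements of $\Omega_j(R,\tau R)$ whose corner lies in $\mathcal E$, and we count these among the further matrices.

Let $g$ be any other element, say $g\in U^-\gamma_0g_j\Gamma U^+$ with $\gamma_0\in\Gamma$. Choose $\gamma\in F\cap\gamma_0\Gamma'$ satisfying (\ref{Eq: shortening}) for $A=A(g)$, in a way that depends only on $A(g)$ and the coset $\gamma_0\Gamma'$. By Lemma \ref{Lem: invertible corner}, we can write
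\[
g=u^-(\xi)\,\gamma g_j\gamma'\,u^+(\eta),\qquad (\xi,\eta)\in M,\quad \gamma'=A_j^{-1}\gamma^{-1}A(g)\in\Gamma.
\]
Here $\|\gamma'\|=O(\kappa R)$ by (\ref{Eq: shortening}), and $\|\gamma\|\leq\kappa R$ since $F$ is finite. It follows from (\ref{Eq: coordinates}) that $\|(\xi,\eta)\|\leq\tau R+O(\kappa R)\leq2\tau R$. For $0\leq i\leq r$, put
\[
g^{(i)}=u^-(\xi)\,\gamma g_i\gamma'\,u^+(\eta).
\]
Then $g^{(j)}=g$ and $\sum_ik_ig^{(i)}\in J$. So modulo $J$, the matrix $g$ is a linear combination of the $g^{(i)}$ with $i\neq j$.

First suppose $i\neq0,j$. Then $A(g^{(i)})=\gamma A_iA_j^{-1}\gamma^{-1}A(g)$, so $c_i\|A(g^{(i)})\|\leq\rho R$ by (\ref{Eq: shortening}). By (\ref{Eq: coordinates}), the differences
\begin{align*}
X(g^{(i)})-X(g)&=\bigl(X(g_i)-X(g_j)\bigr)\gamma^{-1},\\
Y(g^{(i)})-Y(g)&=\gamma'^{-1}\bigl(Y(g_i)-Y(g_j)\bigr)
\end{align*}
have norm $O(\kappa R)$. Hence $g^{(i)}\in\Omega_i(\rho R,(1+\varepsilon)\tau R)$ if $\kappa$ is small enough.

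It remains to count the matrices $g^{(0)}$ which occur. The pair $(\gamma,\gamma')$ is determined by $A(g)$ and one of finitely many cosets, so there are $O(R^2)$ such pairs. Fix one of them. By Lemma \ref{Lem: singular corner}, the matrix $\gamma g_0\gamma'$ is fixed by a non-zero $z\in M$ with $\|z\|=O(\kappa R)$, and so $g^{(0)}$ depends only on $(\xi,\eta)$ modulo $\ZZ z$. A coset of $\ZZ z$ meeting the ball of radius $2\tau R$ in $M$ has at least $\tau R/\|z\|$ points in the ball of radius $3\tau R$. The number of such cosets is therefore $O(R^N\|z\|/R)=O(\kappa R^N)$. Altogether $g^{(0)}$ takes $O(\kappa R^{2+N})$ values, as required.
\end{proof}

\begin{Corollary}\label{Cor: small dimension}
We have $d(R,R)=o(R^{2+N})$ as $R\to\infty$.
\end{Corollary}

\begin{proof}
Put
\[
\delta=\sup_{\tau>0}\ \limsup_{R\to\infty}\frac{d(R,\tau R)}{R^2(\tau R)^N},
\]
which is finite by (\ref{Eq: trivial bound}). Proposition \ref{Prop: recursion} gives $\delta\leq\rho^2(1+\varepsilon)^N\delta+\varepsilon$ for all $\varepsilon>0$. Since $\rho<1$, we conclude that $\delta=0$.
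\end{proof}

\subsection{Matrices with corners of rank one}

In the last proof, the translates $\gamma g_0\gamma'$ were negligible because their stabilizers were generated by short vectors. We now use the translates $g_0\gamma$, most of which have long stabilizers. Put
\[
\Sigma(R)=\bigl\{u^-(\xi)g_0\gamma u^+(\eta)\colon \gamma\in\Gamma,\ \|\gamma\|\leq R,\ (\xi,\eta)\in M,\ \|(\xi,\eta)\|\leq R\bigr\}.
\]

\begin{Lemma}\label{Lem: many singular}
There is a constant $c>0$ such that $|\Sigma(R)|\geq cR^{2+N}$ for all large $R$.
\end{Lemma}

\begin{proof}
We write $f\gg f'$ if $f/f'$ is bounded below by a positive constant for large $R$. Let $\nu\in\ZZ^2$ be a primitive vector spanning the kernel of $A(g_0)$. We claim that there are $\gg R^2$ elements $\gamma\in\Gamma$ with $\|\gamma\|\leq R$ for which the vectors $\gamma^{-1}\nu$ are pairwise non-proportional and of length $\gg R$.

Fix a small $\lambda>0$. There are $\gg R^2$ pairwise non-proportional primitive vectors $p$ with $\lambda R\leq\|p\|\leq2\lambda R$. Each can be completed to a matrix in $\SL_2(\ZZ)$ whose second column is no longer than $p$. Hence $p=\sigma\nu$ for some $\sigma\in\SL_2(\ZZ)$ with $\|\sigma\|=O(\|p\|)$. A positive proportion of these $\sigma$ lie in a single coset $s\Gamma$, where $s$ belongs to a fixed finite transversal. For them, put $\gamma=\sigma^{-1}s\in\Gamma$. Then $\gamma^{-1}\nu=s^{-1}p$, and $\|\gamma\|\leq R$ if $\lambda$ is small enough. This proves the claim.

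The kernel of the corner of $u^-(\xi)g_0\gamma u^+(\eta)$ is spanned by $\gamma^{-1}\nu$, so distinct $\gamma$ from the claim contribute disjoint subsets of $\Sigma(R)$. Let $(\xi_0,\eta_0)$ generate the stabilizer of $g_0$. By Lemma \ref{Lem: singular corner}, we have $\eta_0=\nu y$ for a non-zero integer row $y$, and the stabilizer of $g_0\gamma$ is generated by $(\xi_0,\gamma^{-1}\nu y)$. This has norm $\gg R$. So the map $(\xi,\eta)\mapsto u^-(\xi)g_0\gamma u^+(\eta)$ is boundedly many-to-one on the ball of radius $R$ in $M$, and each $\gamma$ contributes $\gg R^N$ matrices.
\end{proof}

Comparing the two counts yields the result of this section.

\begin{Theorem}\label{Thm: singular corners}
The space $J$ contains a non-zero element supported on $U^-g_0\Gamma U^+$. In particular, every matrix in its support has a corner of rank one.
\end{Theorem}

\begin{proof}
By (\ref{Eq: relation}), each element $u^-(\xi)g_0\gamma u^+(\eta)$ of $\Sigma(R)$ is congruent modulo $J$ to a linear combination of the matrices $u^-(\xi)g_j\gamma u^+(\eta)$ with $1\leq j\leq r$. By (\ref{Eq: coordinates}), these lie in $\Omega_j(C_1R,C_1R)$ for a constant $C_1$. So by Corollary \ref{Cor: small dimension}, the span of $\Sigma(R)$ modulo $J$ has dimension $o(R^{2+N})$. On the other hand, by Lemma \ref{Lem: many singular} the image of $\Sigma(R)$ in $\PSL_n(\QQ)$ has at least $\frac c2R^{2+N}$ elements. For large $R$, they are linearly dependent modulo $J$.
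\end{proof}

\section{The ideals of the group algebra}

Throughout the section, $I$ is a non-zero ideal of $K\overline G$. We first move a relation in $I$ into the position required by Section \ref{Sec: counting}, and then apply Lemma \ref{Lem: product} three times.

\subsection{Relations fixing a line}

Let $w\in\SL_n(\ZZ)$ send $e_2$ to $e_3$ and $e_3$ to $-e_2$, and fix the other standard basis vectors. Its corner has rank one.

\begin{Lemma}\label{Lem: general position}
Let $h_1,\dots,h_r\in G$ be non-scalar and pairwise non-proportional. Then there is some $x\in G$ such that the corners of the matrices $xh_jx^{-1}w$ are invertible and pairwise non-proportional.
\end{Lemma}

\begin{proof}
Let $\mathcal P$ be the variety of pairs $(W,W')$ of subspaces of $\CC^n$ with $\dim W=2$, $\dim W'=n-2$ and $W\cap W'\neq0$. The pairs with $e_1\in W\cap W'$ form a product of two Grassmannians whose $\SL_n(\CC)$-translates cover $\mathcal P$, so $\mathcal P$ is irreducible. The pairs with $\dim W\cap W'=1$ form an open orbit, which contains $P_0=(\langle e_1,e_3\rangle,\langle e_3,\dots,e_n\rangle)$. Hence $GP_0$ is Zariski dense in $\mathcal P$.

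If $(W,W')=x^{-1}P_0$, then the corner of $xhx^{-1}w$ is the matrix of the map $W\to\CC^n/W'$ induced by $h$, in bases not depending on $h$. Each of our finitely many requirements is thus an open condition on $\mathcal P$, and it suffices to satisfy them one at a time.

Since $h_j$ is not scalar and $n\geq3$, there are $v,v'$ such that $v,h_jv,h_jv'$ are linearly independent. Let $W=\langle v,v'\rangle$, and let $W'$ be a complement of $h_jW$ containing $v$. Then the map induced by $h_j$ is invertible.

For $i\neq j$, there is some $v$ such that $h_iv$ and $h_jv$ are linearly independent. Let $W'$ be a complement of their span, and let $W$ be a plane containing $v$ with $W\cap W'\neq0$. Then the maps induced by $h_i$ and $h_j$ are not proportional.
\end{proof}

\begin{Proposition}\label{Prop: line}
The ideal $I$ contains a non-zero element supported on the stabilizer of a line in $\QQ^n$.
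\end{Proposition}

\begin{proof}
We may assume that $I$ is proper. Multiplying by a group element, we find some $a_0\in I$ with support $\{1,h_1,\dots,h_r\}\subseteq\overline G$, where $r\geq1$. Take $x$ as in Lemma \ref{Lem: general position}. As $w$ normalizes $\Delta$, the space $J=Iw$ is closed under left and right multiplication by $\Delta$. It contains $a=xa_0x^{-1}w$, which has the form (\ref{Eq: relation}) with $g_0=w$. By Theorem \ref{Thm: singular corners}, there is a non-zero $b\in J$ supported on the set $\Omega$ of elements of $\PSL_n(\QQ)$ with corners of rank one.

By Lemma \ref{Lem: singular corner}, each $g\in\Omega$ has an infinite cyclic stabilizer $\ZZ s_g$ in $M$. Fix $g_*\in\supp b$, and let $\Omega_0$ be the set of those $g\in\Omega$ for which $s_g$ is proportional to $s_{g_*}$. This set is $M$-invariant, and for $g\in\Omega\setminus\Omega_0$ all orbits of $s_g$ on $\Omega_0$ are infinite. Lemma \ref{Lem: product} gives a non-zero $b'\in J$ supported on $\Omega_0$.

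Some non-zero $(\xi,\eta)\in M$ fixes $g_*$ and every $g\in\supp b'$. For such $g$, we have
\[
g\,u^+(-\eta)\,g^{-1}=u^-(\xi)=g_*\,u^+(-\eta)\,g_*^{-1},
\]
so $gg_*^{-1}$ commutes with $u^-(\xi)$. As $\xi$ has rank one, $u^-(\xi)$ is a transvection, and $gg_*^{-1}$ stabilizes its center. Finally, $g_*\in\overline Gw$ implies that $b'g_*^{-1}\in I$.
\end{proof}

\subsection{Polynomials in transvections}

\begin{Proposition}\label{Prop: center}
Suppose $I$ contains a non-zero element supported on the stabilizer of a line $\QQ v$. Then every transvection in $G$ with center $\QQ v$ is algebraic modulo $I$. The analogous statement holds for lines of rows and axes.
\end{Proposition}

\begin{proof}
The second statement follows from the first by taking inverse transposes, which preserves the standing assumption.

Let $P$ be the stabilizer of $\QQ v$ in $G$, and let $V=G\cap\{1+v\psi\colon\psi v=0\}$. This is a torsion-free abelian normal subgroup of $P$, which we identify with its image in $\overline P$. It contains a nontrivial power of each transvection with center $\QQ v$. Suppose $g\in P$ centralizes $V$, and let $gv=\lambda v$. Then $\psi g=\lambda\psi$ whenever $\psi v=0$, so $g=\lambda(1+v\psi')$ for some $\psi'$ with $\psi'v=0$. Taking determinants gives $\lambda^n=1$, so the image of $g$ in $\overline P$ lies in $V$.

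We first show that $I\cap KV\neq0$. Let $V\times V$ act on $\overline P$ by $(x,y)g=xgy^{-1}$. Take a non-zero $b\in I\cap K\overline P$, fix $g_*\in\supp b$, and put $\Omega_0=Vg_*$. If $g\in\overline P\setminus\Omega_0$, then by the previous paragraph there is some $y\in V$ with $gyg^{-1}\neq g_*yg_*^{-1}$. The pair $(gyg^{-1},y)$ fixes $g$. It acts on $\Omega_0$ as left multiplication by the nontrivial element $gyg^{-1}g_*y^{-1}g_*^{-1}$ of $V$, and so has only infinite orbits there. By Lemma \ref{Lem: product}, some non-zero element of $I$ is supported on $Vg_*$. Hence $I\cap KV\neq0$.

Now let $t=1+v\phi\in G$ be a transvection. Put
\[
V'=G\cap\{1+y\phi\colon\phi y=0\},\qquad V_0=V\cap V'=G\cap(1+\QQ v\phi).
\]
For $u=1+y\phi\in V'$ and $g=1+v\psi\in V$, we have
\[
ugu^{-1}=\bigl(1-(\psi y)v\phi\bigr)g.
\]
So the abelian group $V_0\times V'$ acts on $V$ by $(z,u)g=zugu^{-1}$, and preserves each coset of $V_0$. Take a non-zero $b\in I\cap KV$, fix $g_*=1+v\psi_*\in\supp b$, and put $\Omega_0=V_0g_*$. If $g=1+v\psi\in V\setminus\Omega_0$, then $\psi-\psi_*\notin\QQ\phi$. Thus there is some $u=1+y\phi\in V'$ with $\psi y\neq\psi_*y$. The pair $(1+(\psi y)v\phi,\,u)$ fixes $g$, and acts on $\Omega_0$ as multiplication by $1+(\psi y-\psi_*y)v\phi$, which has infinite order. Lemma \ref{Lem: product} now gives $I\cap KV_0\neq0$.

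The group $V_0$ embeds in $\QQ$, so it is locally cyclic. Hence some nontrivial element of $V_0$ is algebraic modulo $I$. This element shares a nontrivial power with $t$, so $t$ is algebraic modulo $I$ as well.
\end{proof}

\begin{Proposition}\label{Prop: all transvections}
Every transvection in $G$ is algebraic modulo $I$.
\end{Proposition}

\begin{proof}
By Propositions \ref{Prop: line} and \ref{Prop: center}, there is a line $\QQ v$ such that all transvections in $G$ with center $\QQ v$ are algebraic. Let $\QQ v'$ be any line. Since $n\geq3$, there is a non-zero row $\phi$ with $\phi v=\phi v'=0$.

A nontrivial power of $1+v\phi$ lies in $G$ and is algebraic, so $I$ has a non-zero element supported on the stabilizer of $\QQ\phi$. By Proposition \ref{Prop: center}, a nontrivial power of $1+v'\phi$ is algebraic. So $I$ has a non-zero element supported on the stabilizer of $\QQ v'$. By Proposition \ref{Prop: center} again, all transvections in $G$ with center $\QQ v'$ are algebraic.
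\end{proof}

Bounded generation now gives the main theorem.

\begin{Theorem}\label{Thm: main}
Let $n\geq3$ and let $K$ be any field. Let $H$ be a finite index subgroup of $\PSL_n(\ZZ)$, or let $H=\PSL_n(\OO)$ for a subring $\OO$ of $\QQ$. Then every non-zero two-sided ideal of $KH$ has finite codimension.
\end{Theorem}

\begin{proof}
The preimage $G$ of $H$ in $\SL_n(\QQ)$ satisfies the standing assumption, and $H=\overline G$. Let $I$ be a non-zero ideal. Call a subset of $G$ \emph{small} if its span modulo $I$ is finite dimensional. Finite unions and finite products of small sets are small, and we need to show that $G$ is small. By Proposition \ref{Prop: all transvections}, each transvection in $G$ generates a small subgroup.

Suppose $G\leq\SL_n(\ZZ)$. By Theorem \ref{Thm: CK}, we have $\SL_n(\ZZ)=\langle t_1\rangle\cdots\langle t_l\rangle$ for some transvections $t_i$. Write $g\in G$ as $\prod_it_i^{qm_i+r_i}$ with $0\leq r_i<q$, and put $x_i=t_1^{r_1}\cdots t_i^{r_i}$ and $x_0=1$. Then
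\[
g=\prod_{i=1}^l\bigl(x_{i-1}t_i^qx_{i-1}^{-1}\bigr)^{m_i}\cdot x_l.
\]
The matrices $x_{i-1}t_i^qx_{i-1}^{-1}$ are transvections in $\Delta$, and therefore $x_l\in G$. There are finitely many choices for the $r_i$, so $G$ is small.

Suppose $G=\SL_n(\OO)$, and fix $i\neq j$. The group $E_{ij}(\OO)$ is the directed union of the groups $\langle E_{ij}(1/s)\rangle$, where $s$ ranges over the positive integers invertible in $\OO$. Since $n\geq3$, diagonal matrices in $G$ conjugate these groups to one another. So their spans modulo $I$ have the same finite dimension, and $E_{ij}(\OO)$ is small. By Theorem \ref{Thm: CK} and the comment following it, $G$ is small.
\end{proof}

\begin{Corollary}\label{Cor: faithful}
Let $H$ and $K$ be as in Theorem \ref{Thm: main}. Then every finitely generated $KH$-module of infinite dimension is faithful. In particular, this holds for infinite dimensional simple modules. Moreover, $KH$ satisfies the ascending chain condition on two-sided ideals.
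\end{Corollary}

\begin{proof}
Every proper quotient of $KH$ is finite dimensional. So its finitely generated modules are finite dimensional, and its chains of ideals are finite.
\end{proof}

\begin{Corollary}\label{Cor: rational}
Let $n\geq3$ and let $K$ have characteristic $p>0$. Then the augmentation ideal is the only non-zero proper ideal of $K\PSL_n(\QQ)$.
\end{Corollary}

\begin{proof}
Let $I$ be a non-zero proper ideal. By Theorem \ref{Thm: main}, the quotient algebra has finite dimension, say $m$. Over the algebraic closure of $K$, we may triangularize the action of the abelian group $E_{ij}(\QQ)$ on it by left multiplication. The diagonal entries are characters of $\QQ$. They take only finitely many values, since the matrices $E_{ij}(x)$ with $x\neq0$ are conjugate. As $\QQ$ is divisible, these characters are trivial, so every $E_{ij}(x)$ acts unipotently. If $p^k\geq m$, it follows that $E_{ij}(x)=E_{ij}(x/p^k)^{p^k}$ acts trivially. The elementary matrices generate $\SL_n(\QQ)$, so $I$ contains the augmentation ideal, which has codimension one.
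\end{proof}

\begin{Remark}
The proof uses both unipotent subgroups and a copy of $\SL_2(\ZZ)$ normalizing them. It does not settle the corresponding question for general lattices of higher rank, and in particular says nothing about cocompact lattices.
\end{Remark}

\section{Examples}

We begin by showing the last reduction of Proposition \ref{Prop: center} in the smallest case.

\begin{Example}
Let $G=\SL_3(\ZZ)$, and put $t=E_{13}(1)$, $g=E_{12}(1)$ and $u=E_{23}(1)$. Suppose an ideal $I$ contains $b=f_0(t)+f_1(t)g$ for polynomials $f_0,f_1$ with $f_0\neq0$. The map $x\mapsto tuxu^{-1}$ fixes every $t^kg$, and acts freely on $\langle t\rangle$. Hence
\[
b-tubu^{-1}=(1-t)f_0(t)
\]
is a non-zero element of $I$, and $t$ is algebraic modulo $I$.
\end{Example}

The next two examples show that the hypotheses on the rank and on the center cannot be dropped.

\begin{Example}
The group $\PSL_2(\ZZ)\cong C_2*C_3$ maps onto the infinite triangle group of type $(2,3,6)$ with nontrivial kernel. So its group algebra is not just infinite over any field. For $n=2$ the group $M$ is trivial and no corner has rank one, so there is nothing to play the role of $g_0$ in (\ref{Eq: relation}).
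\end{Example}

\begin{Example}
If $n$ is even, then the kernel of $K\SL_n(\ZZ)\to K\PSL_n(\ZZ)$ is a non-zero ideal of infinite codimension. It is generated by the difference of two proportional matrices, which Lemma \ref{Lem: general position} cannot separate.
\end{Example}

Finally, not every ideal is detected by a normal subgroup.

\begin{Example}
Let $K$ have characteristic $0$, let $H$ be as in Theorem \ref{Thm: main}, and let $I$ be the kernel of the conjugation action of $KH$ on $n\times n$ matrices over $K$. Then $I$ contains $(1-t)^3$ for every transvection $t$ in $H$. However, $H$ acts faithfully, so $I$ contains no element $1-g$ with $g\neq1$. Thus `algebraic' cannot be replaced by `of finite order' in Proposition \ref{Prop: all transvections}. Taking $H=\PSL_n(\QQ)$, we also see that Corollary \ref{Cor: rational} fails in characteristic $0$.
\end{Example}

\end{document}
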